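\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}

\title[Critical drift in BMO]{Regularity and loss of continuity for nonlocal equations with critical drift in BMO}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of $u_t+b\cdot Du+(-\Delta)^{1/2}u=f$ are known to be H\"older continuous if the drift is bounded, and also if it is divergence free and belongs to BMO. We determine, up to a dimensional constant, when the two kinds of drift can be added. If $|b_0|\le B$ and the BMO seminorm of $b_1$ is at most $c/(1+B)$, then there is a H\"older estimate for $b=b_0+b_1$, with no condition on the divergence. In dimension $n\ge2$, for every $B>0$, continuity can be lost in finite time when that seminorm is at most $C/(1+B)$, even with $b_1$ divergence free. In particular, the estimate of Caffarelli and Vasseur is false for compressible drifts, and it does not survive arbitrarily small bounded perturbations.
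\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the continuity of solutions of a nonlocal equation whose drift has the same order as its diffusion and is allowed to be unbounded.

The model is
\begin{equation}\label{eq:main}
u_t+b(t,x)\cdot Du+\Lambda u=f,\qquad \Lambda=(-\Delta)^{1/2}.
\end{equation}
It appears in stochastic control. If two players steer a Cauchy process, the value function satisfies
\begin{equation}\label{eq:isaacs}
u_t+\Lambda u+\inf_\beta\sup_\alpha b_{\alpha,\beta}\cdot Du=f.
\end{equation}
This is \eqref{eq:main} with a drift about which only its size is known. The model also appears in fluid mechanics, where $b$ is a singular integral of a bounded function. Such a drift belongs to BMO but need not be bounded. Both $L^\infty$ and BMO are invariant under the scaling of the equation.

There are two regularity theories for \eqref{eq:main}, one for each of these situations. The first is variational. L. Caffarelli and A. Vasseur \cite{CV} proved a H\"older estimate for divergence free drifts in $L^\infty_t\mathrm{BMO}_x$ by the method of De Giorgi. A. Kiselev and F. Nazarov \cite{KN} gave another proof by duality. The second theory rests on the maximum principle. L. Silvestre \cite{S1,S2} proved a H\"older estimate for arbitrary bounded drifts. H. Chang Lara \cite{CL} extended the fully nonlinear theory of Caffarelli and Silvestre \cite{CS} to non symmetric kernels, assuming that the total drift, including the part produced by the odd part of the kernel, is bounded at every scale. Parabolic equations and more general kernels were treated by Chang Lara and G. D\'avila \cite{CLD} and by R. Schwab and Silvestre \cite{SS}, again with bounded drift. In the opposite direction, Silvestre, V. Vicol and A. Zlato\v s \cite{SVZ} showed that continuity can be lost for drifts in supercritical spaces.

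As observed in \cite{S2}, the second theory removes the divergence condition at the price of replacing BMO by $L^\infty$. It is natural to ask whether that price is necessary, and whether there is at least a theorem for the sum of one drift of each kind. To our knowledge neither question had been answered. Let $[\,\cdot\,]_*$ be the seminorm of $L^\infty_t\mathrm{BMO}_x$ and consider
\[
b=b_0+b_1,\qquad \|b_0\|_\infty\le B,\qquad [b_1]_*\le A.
\]
We prove that there are constants $0<c<C$, depending only on the dimension, for which the following holds.
\begin{enumerate}
\item If $A(1+B)\le c$, then solutions satisfy a H\"older estimate that depends only on $n$ and $B$ (Theorem \ref{thm:holder}). Nothing is assumed about the divergence, and the estimate extends to \eqref{eq:isaacs} (Corollary \ref{cor:nonlinear}).
\item If $n\ge2$, $B>0$ and $A(1+B)\ge C$, then there is such a drift, with $\dv b_1=0$, for which the solution with initial value $\sin x_1$ loses its continuity in finite time (Theorem \ref{thm:loss}). For $n\ge3$ no modulus of continuity holds for time independent equations either (Corollary \ref{cor:stationary}).
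\end{enumerate}
Thus the answer to both questions is governed by the product $A(1+B)$. For divergence free $b_1$ and $B=0$ the estimate of \cite{CV} holds for every $A$. By (2), once $A$ is large it fails for every $B>0$, however small. Likewise the estimate for bounded drifts fails after adding a divergence free field of arbitrarily small seminorm, once $B$ is large.

Here is an informal reason for the threshold. A drift of size $B\gg1$ can concentrate the underlying process on a set of density $e^{-cB^2}$, and it cannot do better. A shear flow of seminorm $A$ can have velocity $AB^2$ on that set. Seen from a larger scale, the two together act as a drift of size $AB^2$. If this exceeds $B$, the operation can be repeated to produce a drift of any size.

The positive result comes from an Aleksandrov-Bakelman-Pucci (ABP) estimate with right hand side in $L^q$, $q\simeq(1+B)^2$. We prove it through higher integrability of adjoint solutions, as E. Fabes and D. Stroock \cite{FSt} did for second order equations, and with a Carleson measure argument in the spirit of \cite{FKP}. Earlier integral estimates were obtained by N. Guillen and Schwab \cite{GS} for a special family of kernels, and by P.-E. Chaudru de Raynal, S. Menozzi and E. Priola \cite{CMP} for critical drifts that are uniformly close to a constant. The step from there to H\"older regularity uses the overlap of the jump kernels, as in \cite{BL,S1}.

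The counterexample is an iterated homogenization, justified by the perturbed test functions of L. C. Evans \cite{Ev}. The generation of a mean drift by a compressible flow is a known effect, see \cite{VA}. Alternating shears that are transported by the larger scales were used by S. Armstrong and Vicol \cite{AV}. Oscillations with transported phases come from convex integration \cite{DLS,Is}.

We do not find the best constants, and the counterexamples do not cover $n=1$ or the time independent case with $n=2$. The positive result is proved for $\Lambda$ only. For the measurable kernels of \cite{CS} integral ABP estimates can fail, as shown by Y. Jiang and L. Xu \cite{JX}.

Section \ref{sec:prelim} fixes the hypothesis and collects the tools we need. Section \ref{sec:abp} contains the ABP estimate, and Section \ref{sec:holder} derives the H\"older estimate from it. The counterexamples are in Section \ref{sec:loss}, which is independent of the previous two.

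\subsection{Notation}

We write $Du$ for the gradient in $x$. For a function $g$ on $\R^n$,
\[
[g]_*=\sup_Q\fint_Q|g-g_Q|,\qquad g_Q=\fint_Qg,
\]
where $Q$ ranges over the cubes with sides parallel to the axes. If $g$ also depends on time, we take the supremum over time as well. Its \emph{time support} is the closure of the set of times at which it is not identically zero.

We denote by $M$ the Hardy-Littlewood maximal operator and by $P_y$ the Poisson kernel. In the half space $\{(x,y):y>0\}$, the symbols $\nabla$ and $\Delta$ act on all $n+1$ variables.

A function is \emph{smooth} if it is bounded and has bounded derivatives of all orders. The letters $c$ and $C$ stand for positive constants that depend only on $n$, unless otherwise stated.

\section{Preliminaries}\label{sec:prelim}

\subsection{The operator}

Recall that
\[
\Lambda u(x)=\frac12\int\big(2u(x)-u(x+z)-u(x-z)\big)\,\nu(dz),\qquad \nu(dz)=c_n|z|^{-n-1}dz.
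\]
On functions of fewer variables $\Lambda$ agrees with the corresponding lower dimensional operator.

\subsubsection{Hypothesis}

Our condition on the drift is that it splits into two Borel vector fields,
\begin{equation}\label{eq:H}
b=b_0+b_1,\qquad \|b_0\|_\infty\le B,\qquad [b_1]_*\le A.
\end{equation}
It is preserved when $b$ is replaced by $\pm b(t_0\pm\rho t,x_0+\rho x)$ with $\rho>0$.

\subsubsection{Classical solutions}

As in \cite{KN,S2}, the estimates are proved for smooth drifts and solutions, with constants independent of the smoothness. The counterexample is smooth until the singular time. No notion of weak solution is therefore needed.

Let $Z$ be the Cauchy process, with generator $-\Lambda$. Then $Z_t$ has the law of $tZ_1$, and $\E|Z_1|^{1/2}<\infty$. For smooth $b$, the \emph{process with drift $b$} is the solution of
\[
X_t=X_0+\int_0^tb(s,X_s)\,ds+Z_t,
\]
with $X_0$ independent of $Z$. The map $X_0\mapsto X_t$ is a diffeomorphism. Its derivatives and those of its inverse have deterministic bounds on bounded time intervals. In particular, if $X_0$ has a bounded density, then the densities of $X_t$, $0\le t\le1$, are uniformly bounded.

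For smooth data, the Cauchy problem for \eqref{eq:main} has a unique smooth solution. It is given by
\begin{equation}\label{eq:rep}
u(t,x)=\E\Big[u(0,X_t)+\int_0^tf(t-s,X_s)\,ds\Big],
\end{equation}
where $X$ starts at $x$ and has drift $-b(t-s,\cdot)$ at time $s$. This implies the maximum principle $\|u(t)\|_\infty\le\|u(0)\|_\infty+t\|f\|_\infty$.

\subsection{Functions of bounded mean oscillation}

We use three classical facts, for which we refer to \cite[Chapters II, IV and V]{St}.

First, let $[g]_*\le A$ and let $Q$ be the unit cube centered at $x_0$. The averages of $g$ over $Q$ and $2^kQ$ differ by at most $CAk$. Hence the John-Nirenberg inequality gives
\begin{equation}\label{eq:JN}
\int_{\R^n}\exp\Big(\frac cA|g-g_Q|\Big)\frac{dx}{(1+|x-x_0|)^{n+1}}\le C.
\end{equation}

Second, $y|\nabla(P_y*g)|^2dxdy$ is a Carleson measure of norm at most $C[g]_*^2$, see \cite{FS}. By the Carleson embedding and the maximal theorem, for $m\ge0$ and $1<p\le2$,
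\begin{equation}\label{eq:carleson}
\iint y\,(P_y*m)^p\,|\nabla(P_y*g)|^2\le C[g]_*^2\int(Mm)^p\le\frac{C}{p-1}[g]_*^2\int m^p.
\end{equation}

Third, by a theorem of R. Coifman and R. Rochberg \cite{CR}, every positive bounded function $m$ satisfies
\begin{equation}\label{eq:CR}
[\log Mm]_*\le C.
\end{equation}

\subsection{Oscillating functions}

\begin{lemma}[Fast oscillations]\label{lem:osc}
Let $a$ and $D\varphi$ be smooth on $\R^n$, and let $\chi$ be smooth on $\R$. As $r\to0$,
\[
\Lambda\big[r\,a\,\chi(\varphi/r)\big]=a\,|D\varphi|\,(\Lambda\chi)(\varphi/r)+o(1).
\]
The error is uniform in $x$ and depends only on bounds for $\|a\|_{C^2}$, $\|\chi\|_{C^2}$ and $\|D\varphi\|_{C^1}$.
\end{lemma}

\begin{proof}
Fix $x$ and set
\[
W_r(z)=a(x+rz)\chi\big(\varphi(x+rz)/r\big),\qquad W(z)=a(x)\chi\big(\varphi(x)/r+D\varphi(x)\cdot z\big).
\]
The error equals $\Lambda(W_r-W)(0)$. The function $W_r-W$ is bounded in $C^2$, and $|W_r-W|\le Cr(1+|z|^2)$. Its second difference at the origin is thus at most $C\min\{1,|z|^2,r(1+|z|^2)\}$. The integral of this bound against $\nu$ tends to zero.
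\end{proof}

\section{Aleksandrov-Bakelman-Pucci estimate}\label{sec:abp}

We show that the density of the process is integrable to a power $p>1$. The quantity we follow in time is the $L^p$ norm of its harmonic extension. The drift can increase this quantity, and the Main Lemma bounds the rate at which it does so.

\subsection{Hypothesis}

Let $0<\theta\le1/6$ and $p=1+\theta$. Let $m$ be a bounded probability density on $\R^n$, and let $b$ be a bounded vector field on $\R^n$ that satisfies \eqref{eq:H}. For $y>0$ define
\begin{equation}\label{eq:defs}
G=P_y*m,\qquad v=\frac{P_y*(bm)}{G},\qquad \mathcal Q(y)=\int v\cdot D(G^p)\,dx.
\end{equation}
Thus $v$ is the average of the drift at scale $y$ with respect to $m$.We have $|\nabla^jP_y|\le C_jy^{-j}P_y$ and
\begin{equation}\label{eq:young}
\int G^p\,dx\le\|P_y\|_p^p\le Cy^{-n\theta}.
\end{equation}
Consequently $|\nabla^jG|\lesssim y^{-j}G$ and $|\nabla^jv|\lesssim y^{-j}$, with constants that may depend on $\|b\|_\infty$. These bounds serve only to justify the integrations by parts below. In particular, if $|\nabla^j\Phi|\lesssim y^{-j}G^p$ for $j\le2$, then for every $\delta>0$,
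\begin{equation}\label{eq:green}
\iint_{y>\delta}(y-\delta)\,\Delta\Phi\,dxdy=\int\Phi(x,\delta)\,dx.
\end{equation}

\subsection{Main Lemma}

\begin{lemma}[Main Lemma]\label{lem:main}
There is a constant $C_1=C_1(n)$ such that
\[
\theta\int_0^1|\mathcal Q(y)|\,dy\le C_1\Big(B\sqrt\theta+\frac A{\sqrt\theta}\Big)\int m^p.
\]
\end{lemma}

\begin{proof}
Put $\ell=\nabla G/G$. Since $\Delta G^p=p\theta G^p|\ell|^2$, formula \eqref{eq:green} with $\delta\to0$ gives
\begin{equation}\label{eq:square1}
p\theta\iint y\,G^p|\ell|^2=\int m^p.
\end{equation}
We claim that also
\begin{equation}\label{eq:square2}
\iint y\,G^p|\nabla v|^2\le C\Big(B^2+\frac{A^2}{\theta^2}\Big)\int m^p.
\end{equation}

Let $\tilde b=P_y*b_1$ and $w=v-\tilde b$. The functions $G$, $Gv$ and $\tilde b$ are harmonic, so
\[
\Delta w+2(\ell\cdot\nabla)w=-2(\ell\cdot\nabla)\tilde b.
\]
It follows that
\[
G^{-p}\Delta(G^p|w|^2)=p\theta|\ell|^2|w|^2+2|\nabla w|^2+4\theta\,w\cdot(\ell\cdot\nabla)w-4\,w\cdot(\ell\cdot\nabla)\tilde b.
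\]
The absolute values of the last two terms are bounded, respectively, by
\[
|\nabla w|^2+4\theta^2|\ell|^2|w|^2\qquad\text{and}\qquad\frac\theta2|\ell|^2|w|^2+\frac8\theta|\nabla\tilde b|^2.
\]
As $\theta\le1/6$, we have $4\theta^2+\theta/2\le p\theta$. Therefore
\begin{equation}\label{eq:bellman}
\Delta(G^p|w|^2)\ge G^p|\nabla w|^2-\frac8\theta G^p|\nabla\tilde b|^2.
\end{equation}

The function $w$ is bounded. As $y\to0$, we have $G\to m$ almost everywhere, and $w\to b-b_1=b_0$ almost everywhere on $\{m>0\}$. Moreover $G\le CMm$. By dominated convergence,
\[
\lim_{\delta\to0}\int(G^p|w|^2)(x,\delta)\,dx=\int m^p|b_0|^2\le B^2\int m^p.
\]
Now \eqref{eq:green}, \eqref{eq:bellman} and \eqref{eq:carleson} yield
\[
\iint y\,G^p|\nabla w|^2\le B^2\int m^p+\frac8\theta\iint y\,G^p|\nabla\tilde b|^2\le\Big(B^2+\frac{CA^2}{\theta^2}\Big)\int m^p.
\]
Since $v=w+\tilde b$, one more use of \eqref{eq:carleson} proves \eqref{eq:square2}.

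Next we differentiate $\mathcal Q$ and integrate by parts in $x$:
\[
\mathcal Q'(y)=\int\big(\p_yv\cdot D(G^p)-\dv_xv\;\p_y(G^p)\big)\,dx.
\]
Hence $|\mathcal Q'|\le C\int G^p|\ell||\nabla v|\,dx$. Since $\mathcal Q(y)\to0$ as $y\to\infty$,
\[
\int_0^1|\mathcal Q|\,dy\le\int_0^\infty y|\mathcal Q'|\,dy\le C\Big(\iint y\,G^p|\ell|^2\Big)^{1/2}\Big(\iint y\,G^p|\nabla v|^2\Big)^{1/2}.
\]
The Lemma follows from \eqref{eq:square1} and \eqref{eq:square2}.
\end{proof}

Fix $c_1=c_1(n)>0$ with $C_1c_1\le1/4$ and $c_1^2\le\min\{1/6,1/(2n)\}$. For the rest of this section and throughout the next one we take
\begin{equation}\label{eq:choice}
A=\frac{c_1^2}{1+B},\qquad \theta=\frac{c_1^2}{(1+B)^2},\qquad p=1+\theta.
\end{equation}
The right hand side in Lemma \ref{lem:main} is then at most $\frac12\int m^p$.

\begin{theorem}[ABP estimate]\label{thm:abp}
Let $b$ be smooth and satisfy \eqref{eq:H} and \eqref{eq:choice}. For every starting point, the process with drift $b$ has a density $m(t,\cdot)$ for almost every $t\in(0,1)$, and
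\begin{equation}\label{eq:Lp}
\int_0^1\!\!\int m^p\,dxdt\le C.
\end{equation}
Consequently, smooth solutions of \eqref{eq:main} satisfy
\[
\|u(1)\|_\infty\le\|u(0)\|_\infty+C\|f\|_{L^q((0,1)\times\R^n)},\qquad q=1+1/\theta.
\]
\end{theorem}

\begin{proof}
Suppose first that $X_0$ has a bounded density. Then $m$ is bounded, so the left hand side of \eqref{eq:Lp} is finite. Define $G$, $v$ and $\mathcal Q$ at each time by \eqref{eq:defs}. It\^o's formula for $P_y(x-X_t)$ and the identity $\p_yP_y=-\Lambda P_y$ give
\[
\p_tG-\p_yG+\dv_x(vG)=0.
\]
Multiply by $pG^\theta$ and integrate in $x$. The function $H(t,y)=\int G^pdx$ then satisfies
\[
\p_tH-\p_yH=\theta\mathcal Q.
\]
We integrate this over $(0,1)\times(\delta,1)$, let $\delta\to0$, and apply Lemma \ref{lem:main} at each time:
\[
\int_0^1\!\!\int m^p\le\int_0^1H(0,y)\,dy+\int_0^1H(t,1)\,dt+\frac12\int_0^1\!\!\int m^p.
\]
By \eqref{eq:young} and $n\theta\le1/2$, the first two terms on the right are at most $C$. This proves \eqref{eq:Lp} in the present case.

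Thus $|\E\int_0^1f(t,X_t)\,dt|\le C\|f\|_{L^q}$ for continuous $f$ of compact support. Let the initial density concentrate at a point. The process depends continuously on its starting point, so the inequality passes to the limit. By duality we obtain \eqref{eq:Lp} for that starting point. The last assertion follows from \eqref{eq:rep}.
\end{proof}

\section{H\"older regularity}\label{sec:holder}

The ABP estimate shows that the process spends little time where the drift is far from its local average. Two nearby processes therefore stay close for long enough that their jumps overlap.

\subsection{Displacement estimate}

We keep the hypothesis of Theorem \ref{thm:abp}. Given $x_0$, let $\gamma$ solve
\[
\gamma(0)=x_0,\qquad \dot\gamma(t)=\fint_{Q(\gamma(t))}b_1(t,x)\,dx,
\]
where $Q(z)$ is the unit cube centered at $z$. The solution exists because $b_1=b-b_0$ is bounded, which makes the right hand side Lipschitz in $\gamma$.

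\begin{lemma}[Displacement]\label{lem:disp}
If $X$ is the process with drift $b$ started at a point $x$ with $|x-x_0|\le1$, then
\[
\E\int_0^1|b(t,X_t)-\dot\gamma(t)|\,dt\le C(1+B).
\]
In particular, there is $K=K(n,B)\ge1$ such that any two processes with drift $b$, started at distance at most one, satisfy
\begin{equation}\label{eq:K}
\E\,(1+|X_t-X'_t|)^{1/2}\le K\qquad\text{for }0\le t\le1.
\end{equation}
\end{lemma}

\begin{proof}
Call $Y$ the expectation to be estimated. It is finite because $b$ is bounded. We have
\begin{equation}\label{eq:path}
|X_t-\gamma(t)|\le1+|Z_t|+\int_0^1|b(s,X_s)-\dot\gamma(s)|\,ds,
\end{equation}
so $\E\log(1+|X_t-\gamma(t)|)\le C+\log(1+Y)$.

Let $\omega=(1+|x-\gamma(t)|)^{-n-1}$ and $F=c|b_1-\dot\gamma|/A$, with $c$ as in \eqref{eq:JN}. Young's inequality and the bound $\log m\le m^\theta/\theta$ give
\[
Fm\le\omega e^F+m\log\frac m\omega\le\omega e^F+\frac{m^p}\theta+(n+1)\,m\log(1+|x-\gamma(t)|).
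\]
Integrating over $(0,1)\times\R^n$ and using \eqref{eq:JN} and \eqref{eq:Lp}, we find
\[
Y\le B+CA\big(\theta^{-1}+\log(1+Y)\big).
\]
Since $A/\theta=1+B$ and $A\le1$, this implies $Y\le C(1+B)$. Estimate \eqref{eq:K} follows from \eqref{eq:path}, applied to both processes with the same curve $\gamma$.
\end{proof}

\subsection{Regularity}

\begin{theorem}[H\"older regularity]\label{thm:holder}
Let $n\ge1$. There is $c=c(n)>0$ with the following property. Let $B\ge0$ and let $b=b_0+b_1$ be a smooth drift with
\[
\|b_0\|_\infty\le B,\qquad [b_1]_*\le\frac c{1+B}.
\]
Then every smooth solution of \eqref{eq:main} in $[0,1]\times\R^n$ satisfies
\[
|u(t,x)-u(t,x')|\le C\,\frac{|x-x'|^\alpha}{t^\alpha}\big(\|u\|_\infty+\|f\|_\infty\big)
\]
for $0<t\le1$, where $\alpha\in(0,1)$ and $C$ depend only on $n$ and $B$.
\end{theorem}

\begin{proof}
Take $c=c_1^2$ and normalize $\|u\|_\infty+\|f\|_\infty\le1$. For $\alpha\in(0,1/4]$ to be chosen, let
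\[
S=\sup_{0<t\le1,\ x\ne x'}\frac{t^\alpha|u(t,x)-u(t,x')|}{|x-x'|^\alpha}.
\]
This is finite, and we may assume $S\ge8$. Choose $(t_0,x,x')$ at which the quotient is at least $2^{-\alpha}S$, with $u(t_0,x)>u(t_0,x')$. Put $\rho=|x-x'|$. Since $|u|\le1$ and $S\ge8$, we must have $\rho<t_0/2$. Define
\[
U(s,z)=\frac{u(t_0-\rho s,\rho z)}{u(t_0,x)-u(t_0,x')},\qquad 0\le s\le1.
\]
The denominator is at least $2^{-\alpha}S(\rho/t_0)^\alpha$, which is at least $S\rho/2$. Hence
\[
|U(s,z)-U(s,z')|\le4^\alpha|z-z'|^\alpha,\qquad |U_s+\tilde b\cdot DU-\Lambda U|\le2/S,
\]
where $\tilde b(s,z)=-b(t_0-\rho s,\rho z)$ again satisfies \eqref{eq:H}.

Let $X$ and $X'$ be independent processes with drift $\tilde b$, started at $x/\rho$ and $x'/\rho$. Set
\[
J_s=U(s,X_s)-U(s,X'_s),\qquad R_s=1+|X_s-X'_s|.
\]
Then $J_0=1$ and $|J_s|\le4^\alpha R_s^\alpha$. By \eqref{eq:K} and Jensen's inequality,
\begin{equation}\label{eq:upper}
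\E J_s^2\le(2K)^{4\alpha}.
\end{equation}

On the other hand, It\^o's formula gives $\E J_s\ge1-4/S\ge1/2$ and
\begin{equation}\label{eq:ito}
\E J_1^2\ge1+\E\int_0^1\big(\Gamma(s,X_s)+\Gamma(s,X'_s)\big)\,ds-\frac8S\int_0^1\E|J_s|\,ds,
\end{equation}
where
\[
\Gamma(s,z)=c_n\int\frac{|U(s,\zeta)-U(s,z)|^2}{|\zeta-z|^{n+1}}\,d\zeta.
\]
Restrict both integrals to the ball of radius $R_s$ around $X_s$. There both kernels are at least $c_n(2R_s)^{-n-1}$, and the two numerators add up to at least $J_s^2/2$. Therefore
\[
\Gamma(s,X_s)+\Gamma(s,X'_s)\ge c\,J_s^2/R_s.
\]
Since $\alpha\le1/4$, we have $|J_s|^{2/3}R_s^{1/3}\le2R_s^{1/2}$. H\"older's inequality then gives
\[
\tfrac12\le\E|J_s|\le\big(\E[J_s^2/R_s]\big)^{1/4}\big(\E[|J_s|^{2/3}R_s^{1/3}]\big)^{3/4}\le\big(\E[J_s^2/R_s]\big)^{1/4}(2K)^{3/4}.
\]
Combining these estimates with \eqref{eq:upper} and \eqref{eq:ito}, we obtain a constant $\kappa=\kappa(n,B)\in(0,1)$, independent of $\alpha$, such that
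\[
1+\kappa\le(2K)^{4\alpha}+\frac8S(2K)^{2\alpha}.
\]
Choose $\alpha$ so that $(2K)^{4\alpha}\le1+\kappa/2$. Then $S\le32/\kappa$.
\end{proof}

\begin{remark}
Suppose also that the averages of $b_1$ over unit cubes are bounded by $L$. Its averages over cubes of side $\rho\le1$ are then bounded by $L+C(1+|\log\rho|)$. Lemma \ref{lem:disp} at scale $\rho$ gives
\[
\E|X_\rho-X_0|^\alpha\le C(n,B)\,\rho^\alpha(1+L+|\log\rho|)^\alpha.
\]
By \eqref{eq:rep} and Theorem \ref{thm:holder}, $u$ is then H\"older continuous in time for $t>0$, with any exponent below $\alpha$.
\end{remark}

The next statement applies to classical solutions of \eqref{eq:isaacs} whenever all the fields $b_{\alpha,\beta}$ lie within distance $B$ of $b_1$.

\begin{corollary}[Nonlinear equations]\label{cor:nonlinear}
Let $b_1$ be smooth with $[b_1]_*\le c/(1+B)$, and let $F>0$ be a constant. Suppose that $u$, $u_t$, $Du$ and $\Lambda u$ are bounded and uniformly continuous in $[0,1]\times\R^n$, and that
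\[
|u_t+b_1\cdot Du+\Lambda u|\le B|Du|+F.
\]
Then the estimate of Theorem \ref{thm:holder} holds with $F$ in place of $\|f\|_\infty$.
\end{corollary}

\begin{proof}
Mollifying $u$ changes $F$ and the time interval by arbitrarily small amounts, so we may assume that $u$ is smooth. For $\e>0$ let
\[
N=(|Du|^2+\e^2)^{1/2},\qquad \xi=\frac{u_t+b_1\cdot Du+\Lambda u}{BN+F},\qquad b_0=-B\xi\frac{Du}N.
\]
Then $|\xi|\le1$, and $b_0$ is smooth with $|b_0|\le B$. The function $u$ solves \eqref{eq:main} with drift $b_0+b_1$ and $f=\xi(F+B\e^2/N)$. Apply Theorem \ref{thm:holder} and let $\e\to0$.
\end{proof}

\section{Loss of continuity}\label{sec:loss}

In this section $f=0$. Until the final statements we work in the plane, with functions that are $2\pi$-periodic in $x_1$ and $x_2$. We show that a drift of size $2V$ in the direction $e_1$ can be imitated by a divergence free field together with a drift of size $V$ in the direction $e_2$. Repeating this, we can imitate a drift of any size.

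\subsection{Cells}

We consider functions of $(\tau,s)\in\R/\Z\times\R/2\pi\Z$, where $\tau$ plays the role of time and $\Lambda$ acts in $s$. We write $\fint ds$ for the average in $s$ and $\langle\,\cdot\,\rangle$ for the average in both variables.

A smooth function $h$ with $1+h_s>0$ determines
\begin{equation}\label{eq:cell}
m=1+h_s,\qquad v=\frac{\Lambda h-h_\tau}m.
\end{equation}
Direct substitution shows that
\begin{equation}\label{eq:adjoint}
m_\tau+(vm)_s-\Lambda m=0,\qquad \fint m\,ds=1,\qquad \langle vm\rangle=0.
\end{equation}
Thus $m$ is an invariant density for $\mathcal L=\p_\tau+v\p_s+\Lambda$.

\begin{definition}[Cell]
A cell is a pair of smooth functions $(h,g)$ such that $m>0$, both $v$ and $g$ vanish for $\tau$ near $0$, and
\[
\fint g\,ds=0\ \text{ for every }\tau,\qquad \langle gm\rangle=1.
\]
\end{definition}

The function $g$ will be the profile of a shear flow. Its Lebesgue average is zero, while its average with respect to $m$ is one.

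\begin{lemma}[Correctors]\label{lem:corr}
For every cell there are smooth periodic functions $\chi_1$ and $\chi_2$ with $\mathcal L\chi_1=1-g$ and $\mathcal L\chi_2=-v$.
\end{lemma}

\begin{proof}
Both right hand sides are functions $F$ with $\langle Fm\rangle=0$. By \eqref{eq:adjoint}, every smooth $w$ satisfies
\begin{equation}\label{eq:pairing}
\frac d{d\tau}\fint wm\,ds=\fint(\mathcal Lw)\,m\,ds.
\end{equation}
Let $\mathcal S$ be the map $w(0)\mapsto w(1)$ for the equation $\mathcal Lw=0$. In the usual $H^k$ energy estimates $\Lambda$ gains half a derivative, so $\mathcal S$ maps $L^2$ boundedly into every $H^k$. In particular it is compact on $L^2$.

A fixed point of $\mathcal S$ gives a smooth periodic solution. At its maximum we have $\Lambda w=0$, which forces $w$ to be constant. By the Fredholm alternative the range of $I-\mathcal S$ has codimension one. By \eqref{eq:pairing} this range is the orthogonal complement of $m(0,\cdot)$.

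Now solve $\mathcal Lw=F$ with $w(0)=0$. By \eqref{eq:pairing}, $w(1)=z-\mathcal Sz$ for some $z\in L^2$, and this identity shows that $z$ is smooth. The solution of $\mathcal L\chi=F$ with $\chi(0)=z$ is periodic.
\end{proof}

We need two kinds of cells. The first will be used for small drifts. In it $v$ and $g$ act at different times.

\begin{lemma}[Weak cell]\label{lem:weak}
For every $V>0$ there is a cell with $|v|\le V$ and $[g]_*\le C/\min\{V,1\}$, such that $v$ and $g$ have disjoint time supports.
\end{lemma}

\begin{proof}
Fix nonzero functions $\eta,\tilde\eta\in C_c^\infty(0,1)$ with values in $[0,1]$ and disjoint supports, and extend them periodically. The function
\[
\mu(\tau)=\int_0^\infty e^{-\sigma}\eta(\tau+\sigma)\,d\sigma
\]
is periodic and satisfies $0<\mu\le1$ and $\mu-\mu'=\eta$. Let $\rho=\frac12\min\{V,1\}$ and $h=\rho\mu\sin s$. Then
\[
m=1+\rho\mu\cos s\ge\tfrac12,\qquad v=\frac{\rho\eta\sin s}m,
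\]
so $|v|\le V$. Take $g=2\tilde\eta\cos s\big/\big(\rho\int_0^1\tilde\eta\mu\,d\tau\big)$.
\end{proof}

The second kind of cell produces the concentration on sets of density $e^{-cV^2}$ described in the introduction. We add oscillations one at a time, each moving with the current drift. The drift then changes like a random walk, while the entropy of $m$ grows linearly in the number of steps.

\begin{lemma}[Strong cell]\label{lem:strong}
There is an absolute constant $V_0>4$ such that for every $V\ge V_0$ there is a cell with $|v|\le V$ and $[g]_*\le C/V^2$.
\end{lemma}

\begin{proof}
Fix cutoffs $\eta\in C_c^\infty(0,1)$ and $\zeta\in C_c^\infty(-\frac34,\frac34)$ with values in $[0,1]$, such that $\eta=1$ on $[\frac14,\frac34]$ and $\zeta=1$ on $[-\frac12,\frac12]$. Let
\[
\mathcal E(\rho)=\fint(1+\rho\cos s)\log(1+\rho\cos s)\,ds.
\]
By Jensen's inequality $\mathcal E\ge0$ and $c_0:=\mathcal E(1/2)>0$. Put $N=\lfloor V^2/4\rfloor$.

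We construct functions $h_0=0,h_1,\dots,h_N$ that vanish for $\tau$ outside the support of $\eta$. The functions $m_j$ and $v_j$ given by \eqref{eq:cell} will satisfy $m_j>0$, $|v_j|<V$ and
\begin{align}
\fint m_jv_j^2\,ds&\le j/2&&\text{for every }\tau,\label{eq:ind1}\\
\fint m_j\log m_j\,ds&\ge c_0j/3&&\text{for }\tau\in[\tfrac14,\tfrac34].\label{eq:ind2}
\end{align}

Suppose that $h_j$ is known, with $j<N$. Let $\varphi$ solve $\varphi_\tau+v_j\varphi_s=0$ for $0\le\tau\le1$, with $\varphi(0,s)=s$. Then $\varphi_s>0$ and $\varphi-s$ is periodic in $s$. For a large integer $\lambda$ define
\[
\rho=\tfrac12\eta(\tau)\zeta(v_j/V),\qquad h_{j+1}=h_j+\frac{\rho m_j}{\lambda\varphi_s}\sin\lambda\varphi.
\]
As $\lambda\to\infty$ we have, uniformly in $(\tau,s)$,
\begin{align*}
m_{j+1}&=m_j(1+\rho\cos\lambda\varphi)+o(1),\\
\p_\tau h_{j+1}&=\p_\tau h_j-v_j\rho m_j\cos\lambda\varphi+o(1),\\
\Lambda h_{j+1}&=\Lambda h_j+\rho m_j\sin\lambda\varphi+o(1).
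\end{align*}
The last line is Lemma \ref{lem:osc}. Hence $m_{j+1}>0$ for large $\lambda$, and
\[
v_{j+1}=v_j+\frac{\rho\sin\lambda\varphi}{1+\rho\cos\lambda\varphi}+o(1).
\]
The middle term has absolute value at most one and vanishes where $|v_j|\ge3V/4$. Since $V>4$, we get $|v_{j+1}|<V$ for large $\lambda$.

Because $\varphi_s>0$, in integrals with respect to $s$ we may average over the fast phase $\lambda\varphi$, with an error $o(1)$ that is uniform in $\tau$. Using $\rho\le1/2$, this gives
\begin{align*}
\fint m_{j+1}v_{j+1}^2\,ds&\le\fint m_jv_j^2\,ds+\tfrac14+o(1),\\
\fint m_{j+1}\log m_{j+1}\,ds&=\fint m_j\log m_j\,ds+\fint m_j\,\mathcal E(\rho)\,ds+o(1).
\end{align*}
The first line propagates \eqref{eq:ind1}. Since $j/2\le V^2/8$, Chebyshev's inequality and \eqref{eq:ind1} show that at least half of the mass of $m_j(\tau,\cdot)$ lies in $\{|v_j|\le V/2\}$. On this set $\rho=1/2$ when $\tau\in[\frac14,\frac34]$. The entropy therefore increases by at least $c_0/2+o(1)$, which propagates \eqref{eq:ind2}.

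Take $h=h_N$. Let $g_0(\tau,\cdot)=\log M[m(\tau,\cdot)]$, where $m(\tau,\cdot)$ is regarded as a periodic function on $\R$. Then $g_0\ge\max\{\log m,0\}$, and $g_0=0$ for $\tau$ near $0$. It is Lipschitz because $\log m$ is. By \eqref{eq:CR} we have $[g_0]_*\le C$, and the weak type inequality for $M$ on the circle gives $\fint g_0\,ds\le C$.

Let $g_1$ be a fine mollification of $g_0-\fint g_0\,ds$ in $(\tau,s)$. It has zero average in $s$, vanishes for $\tau$ near $0$, and satisfies $[g_1]_*\le C$. By \eqref{eq:ind2},
\[
\langle g_1m\rangle\ge c_0N/6-C\ge cV^2
\]
if $V_0$ is large. The function $g=g_1/\langle g_1m\rangle$ completes the cell.
\end{proof}

\subsection{Main Lemma}

Fix $T>0$ and a smooth periodic initial value. For a smooth periodic drift $b$ on $[0,T]\times\R^2$, denote by $u^b$ the corresponding solution of \eqref{eq:main} with $f=0$.

\begin{lemma}[Replacing a drift]\label{lem:replace}
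Let $(h,g)$ be a cell and $\e>0$. Let $\bar b$ be a smooth periodic drift, and let $d$ be a smooth periodic function whose time support is contained in $(0,T)$. There are a smooth periodic vector field $\beta$ and a smooth periodic function $d'$ such that:
\begin{enumerate}
\item $\dv\beta=0$, $\beta$ has zero average at each time, and $|d'|\le\|v\|_\infty$.
\item The time supports of $\beta$ and $d'$ lie in $(0,T)$, within distance $\e$ of that of $d$. They are disjoint if those of $g$ and $v$ are.
\item $[\beta]_*\le C\|d\|_\infty[g]_*+\e$.
\item $\|u^{\bar b+de_1}-u^{\bar b+\beta+d'e_2}\|_\infty\le\e$.
\end{enumerate}
The same holds with the two coordinates exchanged.
\end{lemma}

\begin{proof}
Let $k$ be a large integer and $r=k^{-2}$. The implicit constants in $O(\cdot)$ may depend on everything except $k$. On each time interval $I_i=[i/k,(i+1)/k)$ define
\[
\varphi=x_2-(t-i/k)\,\bar b(t,x)\cdot e_2.
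\]
Then
\begin{equation}\label{eq:phase}
D\varphi=e_2+O(1/k),\qquad D^2\varphi=O(1/k),\qquad \varphi_t=-\bar b\cdot e_2+O(1/k).
\end{equation}
Below, all functions of $(\tau,s)$ are evaluated at $(t/r,\varphi/r)$. The results are periodic in $x$ because $1/r$ is an integer.

Call $I_i$ active if it meets the time support of $d$. Let $\hat g(\tau,s)=\int_0^sg(\tau,\sigma)\,d\sigma$, which is periodic. On the active intervals set
\[
\psi=r\,d\,\hat g,\qquad \beta=(\p_2\psi,-\p_1\psi),\qquad d'=v.
\]
On the other intervals set $\beta=0$ and $d'=0$. The endpoints of the intervals correspond to integer values of $\tau$, near which $\hat g$ and $v$ vanish. Hence $\beta$ and $d'$ are smooth, and (1) and (2) hold for large $k$. By \eqref{eq:phase},
\begin{equation}\label{eq:beta}
\beta=d\,g\,e_1+O(1/k).
\end{equation}

To prove (3), fix a time in an active interval and a cube $Q$. Suppose first that the side of $Q$ is less than $r$, and let $x^0$ be its center. In $Q$,
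\[
\beta=d(t,x^0)\,g\Big(\frac tr,\frac{\varphi(t,x^0)+x_2-x^0_2}r\Big)e_1+O(1/k).
\]
The mean oscillation of $\beta$ in $Q$ is thus at most $\|d\|_\infty[g]_*+O(1/k)$.

Suppose next that the side is at least $r$. Along each segment that crosses $Q$ in the direction $e_2$ we have $\frac12\le\p_2\varphi\le2$, so $\varphi/r$ covers an interval of length at least $\frac12$. The average of $|g|$ along the segment is then at most $C\fint|g|\,ds$. This is at most $C[g]_*$, because $g$ has zero average. Hence $\fint_Q|\beta|\le C\|d\|_\infty[g]_*+O(1/k)$, and (3) follows.

To prove (4), write $u=u^{\bar b+de_1}$ and $b'=\bar b+\beta+d'e_2$. With the correctors of Lemma \ref{lem:corr}, define
\[
w=u+r\,\big(d\,\p_1u\,\chi_1+\p_2u\,\chi_2\big)
\]
on the active intervals, and $w=u$ on the others. On an inactive interval $w$ solves the equation with drift $b'$ exactly. On an active one, \eqref{eq:phase} and \eqref{eq:beta} give
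\[
\varphi_t+b'\cdot D\varphi=v+O(1/k).
\]
Together with Lemma \ref{lem:osc}, this yields, uniformly as $k\to\infty$,
\begin{align*}
w_t+b'\cdot Dw+\Lambda w&=u_t+\bar b\cdot Du+\Lambda u+d\,\p_1u\,(g+\mathcal L\chi_1)+\p_2u\,(v+\mathcal L\chi_2)+o(1)\\
&=u_t+(\bar b+de_1)\cdot Du+\Lambda u+o(1)=o(1).
\end{align*}
The function $w$ jumps by $O(r)$ at each of the $O(k)$ endpoints. Applying the maximum principle on one interval after another, we get
\[
\|w-u^{b'}\|_\infty\le o(1)+O(kr)=o(1).
\]
Since $w-u=O(r)$, this proves (4).
\end{proof}

\begin{corollary}[Imitation of large drifts]\label{cor:imitate}
There is an absolute constant $C$ with the following property. Let $B>0$, $\e>0$, and let $d$ be as in Lemma \ref{lem:replace}, of any size. There are smooth periodic fields $b_0$ and $b_1$, with time supports in $(0,T)$, such that $b_1$ has zero average at each time and
\[
\|b_0\|_\infty\le B,\qquad \dv b_1=0,\qquad [b_1]_*\le\frac C{1+B},\qquad \|u^{de_1}-u^{b_0+b_1}\|_\infty\le\e.
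\]
\end{corollary}

\begin{proof}
Choose $N\ge1$ with $|d|\le2^NB$, and put $V_j=2^jB$. Starting from $\bar b=0$ and $d$, we apply Lemma \ref{lem:replace} for $j=N-1,\dots,0$, exchanging the coordinates after each step.

At step $j$ the function to be replaced is bounded by $2V_j$. We use the cell of Lemma \ref{lem:strong} with $V=V_j$ if $V_j\ge V_0$, and that of Lemma \ref{lem:weak} otherwise. The resulting field $\beta_j$ is added to $\bar b$. The new function $d'$ is bounded by $V_j$ and is the one replaced at the next step. At the end let $b_1=\sum_j\beta_j$, and let $b_0$ be the last function $d'$ times its coordinate vector. Then $|b_0|\le B$. We choose tolerances whose sum is at most $\e$, so only $[b_1]_*$ remains to be estimated.

At a step with a strong cell, a small tolerance gives $[\beta_j]_*\le C/V_j$. These steps contribute at most $C/\max\{B,V_0\}$ in total.

Weak cells occur only if $B<V_0$. At such a step $[\beta_j]_*\le CV_0$, and the time supports of $\beta_j$ and $d'$ are at a positive distance. We require the sum of all later tolerances to be smaller than that distance. By Lemma \ref{lem:replace}(2), the time supports of all later fields are then disjoint from that of $\beta_j$. So at each time at most one field that comes from a weak cell is nonzero, and these fields contribute at most $CV_0$ in total. Since $V_0$ is an absolute constant, in all cases $[b_1]_*\le C/(1+B)$.
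\end{proof}

\subsection{Counterexamples}

\begin{theorem}[Loss of continuity]\label{thm:loss}
Let $n\ge2$. There is an absolute constant $C$ such that for every $B>0$ the following holds. There are $T\in(0,2]$ and vector fields $b_0$ and $b_1$, periodic in $x$ and smooth on $[0,T']\times\R^n$ for every $T'<T$, with
\[
\|b_0\|_\infty\le B,\qquad \dv b_1=0,\qquad [b_1]_*\le\frac C{1+B},
\]
for which the solution of
\[
u_t+(b_0+b_1)\cdot Du+\Lambda u=0,\qquad u(0,x)=\sin x_1,
\]
satisfies
\[
u(t_i,z_i)-u(t_i,-z_i)>1
\]
along sequences $t_i\uparrow T$ and $z_i\to0$. In particular $u$, which is classical and bounded by one on $[0,T)\times\R^n$, has no continuous extension to the point $(T,0)$.
\end{theorem}

\begin{proof}
It suffices to consider $n=2$ and then extend everything independently of the other variables. Let $z_i=2^{-i}\frac\pi2e_1$ and $t_0=0$, so that the inequality holds for $i=0$. Suppose that the drift has been defined on $[0,t_i]$, that it vanishes near $t_i$, and that the inequality holds for $i$.

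Fix a smooth periodic function $a(x_1)$ that equals $-x_1\log2$ for $|x_1|\le\pi/2$. The time one flow of $ae_1$ takes $\pm z_i$ to $\pm z_{i+1}$. Fix $\eta\in C_c^\infty(0,1)$ with $\int\eta=1$, and consider on $[t_i,t_i+\delta]$ the function
\[
d(t,x)=\delta^{-1}\eta\big((t-t_i)/\delta\big)\,a(x_1).
\]
The solution $w$ of the transport equation $w_t+d\,\p_1w=0$ with $w(t_i)=u(t_i)$ satisfies
\[
w(t_i+\delta,\pm z_{i+1})=u(t_i,\pm z_i).
\]
Its $C^2$ norm in $x$ is bounded independently of $\delta$. By the maximum principle, $w$ differs by $O(\delta)$ from the solution of \eqref{eq:main} with drift $de_1$ and the same value at $t_i$.

Choose $\delta\le2^{-i}$ so small that the latter solution satisfies the strict inequality for $i+1$ at the time $t_{i+1}=t_i+\delta$. Corollary \ref{cor:imitate} now replaces $de_1$ on $[t_i,t_{i+1}]$ by a drift $b_0+b_1$ with the required bounds. If the tolerance is small, the strict inequality is preserved. The new drift vanishes near both endpoints, so the pieces fit together smoothly. Take $T=\lim t_i$.
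\end{proof}

Theorem \ref{thm:holder} applies in particular to time independent solutions. The threshold is the same for them when $n\ge3$.

\begin{corollary}[Time independent equations]\label{cor:stationary}
Let $n\ge3$. There is a constant $C$ such that for all $B>0$ and $\delta>0$ there is a smooth solution of
\[
(\mathbf b_0+\mathbf b_1)\cdot DU+\Lambda U=F\qquad\text{in }\R^n,
\]
with smooth fields satisfying $|\mathbf b_0|\le B$, $\dv\mathbf b_1=0$ and $[\mathbf b_1]_*\le C/(1+B)$, such that $|U|+|F|\le C$ and $U(x)-U(x')>1$ for two points with $|x-x'|<\delta$.
\end{corollary}

\begin{proof}
Take the planar example of Theorem \ref{thm:loss} and an index $i$ with $2|z_i|<\delta$. Redefine the drift to be zero outside $[0,t_i]$. Let $u$ be the corresponding solution on $[-1,3]$, equal to $e^{-t}\sin x_1$ for $t\le0$. Fix $\zeta\in C_c^\infty(-1,3)$ with $\zeta=1$ on $[0,2]$. For large $W$ evaluate all functions at $(t,x_1,x_2)$ with $t=x_3/W$, and set
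\[
U=\zeta u,\qquad \mathbf b_0=b_0,\qquad \mathbf b_1=b_1+We_3.
\]
As $W\to\infty$, $\Lambda U$ differs uniformly by $o(1)$ from $\zeta$ times the planar $\Lambda u$. The equation therefore holds with $F=\zeta'u+o(1)$.

Clearly $\dv\mathbf b_1=0$. On cubes of side at most $2\pi$, the dependence of $\mathbf b_1$ on $x_3$ contributes $O(1/W)$ to the mean oscillation. On larger cubes the average of $|b_1|$ is at most $C[b_1]_*$, because $b_1$ is periodic with zero average. This gives the bound on $[\mathbf b_1]_*$ for large $W$. The two points are $\pm z_i+Wt_ie_3$.
\end{proof}

\end{document}
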